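\documentclass[11pt,oneside,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,enumerate}
\usepackage[margin=1.1in]{geometry}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Sp}{\mathbb S}
\newcommand{\e}{\mathrm e}
\newcommand{\dif}{\,\mathrm d}
\newcommand{\eps}{\varepsilon}
\newcommand{\cE}{\mathcal E}
\newcommand{\cI}{\mathcal I}
\newcommand{\cN}{\mathcal N}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
\newcommand{\cX}{\mathcal X}
\newcommand{\sK}{\mathscr K}
\newcommand{\jb}[1]{\langle #1\rangle}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
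\allowdisplaybreaks

\begin{document}

\title[Failure of $L^p$-estimates for the Boltzmann equation]
{Failure of $L^p$-estimates for the spatially inhomogeneous Boltzmann equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $f(t,x,v)\geq0$ solve the Boltzmann equation
$$
\partial_tf+v\cdot\nabla_xf=Q(f,f),\qquad (x,v)\in\R^3\times\R^3,
$$
for Maxwell molecules or hard potentials, $0\leq\gamma<1$, with angular cutoff.
Transport alone and collisions alone both propagate $L^p$-bounds. We prove that the full
equation does not, for any $p>1$. For $1<p<6/(3+\gamma)$ and every $\eps\in(0,1)$ we construct
a Schwartz solution on $[0,1]$, with initial mass, energy and entropy at most $\eps$, such that
$$
\|f(0)\|_p\leq\eps\quad\text{and}\quad\|f(t)\|_p\geq1/\eps\quad\text{for all }t\in[\eps,1].
$$
Norm inflation in arbitrarily short time occurs for every $p\in(1,\infty]$. For generic data in
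$L^p$, $1<p<3$, no DiPerna--Lions solution is bounded in $L^p$, even locally. The precise
statements are Theorems \ref{Main} and \ref{Loss}.
\end{abstract}

\maketitle

\section{Introduction}

The free transport equation $\partial_tu+v\cdot\nabla_xu=0$ preserves every Lebesgue norm.
With a diffusion in the velocity one also gains derivatives. For the equation
$$
\partial_tu+v\cdot\nabla_xu=\Delta_v^{\alpha/2}u+h,\qquad\alpha\in(0,2),
$$
Chen and Zhang \cite{CZ} proved the space-time estimate
$$
\|\Delta_x^{\alpha/(2(1+\alpha))}u\|_{L^p}+\|\Delta_v^{\alpha/2}u\|_{L^p}\leq C\|h\|_{L^p},
\qquad p\in(1,\infty),
$$
following earlier $L^2$-estimates that go back to Bouchut \cite{Bo}. Their motivation was the
spatially inhomogeneous Boltzmann equation. Estimates of this kind require $p>1$. It is therefore
a basic question whether large solutions of the nonlinear equation obey an $L^p$-bound for some $p>1$.

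\medskip

We study this question for
\begin{equation}\label{BE}
\partial_tf+v\cdot\nabla_xf=Q(f,f),\qquad f(0)=f_0\geq0,\qquad(x,v)\in\R^3\times\R^3.
\end{equation}
The collision operator is
$$
Q(f,f)(v):=\int_{\R^3}\!\int_{\Sp^2}\big(f(v')f(v_*')-f(v)f(v_*)\big)B\dif\sigma\dif v_*,
$$
where
$$
v'=\frac{v+v_*}2+\frac{|v-v_*|}2\sigma,\qquad v_*'=\frac{v+v_*}2-\frac{|v-v_*|}2\sigma .
$$
Our standing assumption on the kernel is
\begin{equation}\label{Ker}
B=|v-v_*|^\gamma\,b\Big(\frac{v-v_*}{|v-v_*|}\cdot\sigma\Big),\qquad0\leq\gamma<1,\qquad
0<\inf b\leq\sup b<\infty .
\end{equation}
This covers the repulsive potentials $r^{-s}$, $s\geq4$, with Grad's angular cutoff, for which
$\gamma=1-4/s$.

For spatially homogeneous solutions the answer is yes. Propagation of $L^p$-bounds was established by
Carleman \cite{Ca}, Arkeryd \cite{Ar2}, Gustafsson \cite{Gu} and Mouhot and Villani \cite{MV}, and
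without cutoff by Desvillettes and Mouhot \cite{DM}. For \eqref{BE} with large data, the conservation
laws and the $H$-theorem give only the integrability $L\log L$. This is why the global solutions of
DiPerna and Lions \cite{DL} are defined by renormalization; see the survey \cite{Vi}. Stronger bounds
are known under smallness assumptions, as in \cite{DHWY,HJKL}, and under hypotheses on the solution
itself, as in \cite{IS,GHS,HJKLP}.

There are also several negative results. Chen and Holmer \cite{CH} proved ill-posedness in rough
Sobolev spaces by showing that a norm can \emph{decrease} abruptly; see also \cite{CSZ,CGSZ}.
Implosion of the mass density was obtained for $\gamma>\sqrt3$, in \cite{BCG} for the Landau equation
and in \cite{JSWZZ} for the Boltzmann equation. In those examples $f$ itself stays bounded.
Nonuniqueness of finite-entropy solutions for hard spheres was announced in \cite{OAI}. To our
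knowledge, it was not known whether \eqref{BE} satisfies an a priori $L^p$-estimate for $p$ close
to $1$, where one might hope to perturb the $H$-theorem.

\medskip

We show that there is no such estimate. Write $\|\cdot\|_p$ for the norm of $L^p(\R^6)$ and
$$
\cN(f_0):=\int_{\R^6}f_0\big(1+|v|^2+|\log f_0|\big)\dif x\dif v .
$$
For every $p\in(1,\infty]$ and $\eps\in(0,1)$, Theorem \ref{Main} gives a Schwartz solution on an
interval $[0,T]$, $T\leq\eps$, with
$$
\cN(f_0)+\|f_0\|_p\leq\eps,\qquad\|f(T)\|_p\geq1/\eps .
$$
For $p<6/(3+\gamma)$ the norm can be kept large during $[\eps,1]$, so space-time estimates fail as
well. Theorem \ref{Loss} turns this into an actual loss of integrability. It gives a smooth datum in
$L^p$ whose solution is not in $L^p$ at any time $t\in(0,1]$. It also shows that for generic data in
$L^p$, $1<p<3$, no DiPerna--Lions solution belongs to $L^\infty_tL^p_{x,v}$, even locally in $x$.

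The proof builds a refrigerator out of the gas itself. It has three ingredients.
\begin{enumerate}[(a)]
\item If one repeatedly removes the tail $\{v_1>V\}$ of a homogeneous gas and lets the rest relax,
the temperature tends to zero while half of the mass survives. All $L^p$-norms with $p>1$ then become
large. This is the evaporative cooling of atomic physics, proposed by Hess \cite{He}.
\item An absorber $a(t,x_1)$ does not see velocities. Still, if it is carried by a set of Besicovitch
type in the $(t,x_1)$-plane, it can stop almost all particles with $v_1>V$ and almost none of the
others. Sets with such projections are due to Davies \cite{Da} and Falconer \cite{Fa}.
\item A beam of very large speed $U$ acts on a slow gas as an absorber, an effect used in
\cite{CH,CSZ,CGSZ}. We send the beam lengthwise through a flat slab of gas. It can then carry an
arbitrary pattern $a(t,x_1)$, and the particles that it strikes leave through the faces of the slab.
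If the slab has length of order $U^{1-\gamma}$, the mass of the beam is a fixed multiple of the mass of
the gas, while its amplitude tends to zero. So the beam is negligible in $L^p$ for every $p>1$.
\end{enumerate}

The result has the following limits. We do not treat hard spheres, soft potentials, or the
non-cutoff kernels that motivated \cite{CZ}. We do not decide whether intermediate spaces such as
$L\log^2L$ are propagated. Nor do we construct a singularity from Schwartz data.

\medskip

Section 2 contains an existence criterion adapted to slabs, together with ingredients (a) and (b).
In Section 3 we state the main results, carry out (c), and complete the proofs. Two lemmas on
Gaussian bounds are proved in the Appendix.

We write $A\preceq A'$ if $A\leq CA'$ for a constant $C$ whose dependence is stated or clear from
the context. We set $a^+:=\max\{a,0\}$, $\jb v:=(1+|v|^2)^{1/2}$ and
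$E_\alpha(v):=\e^{-\alpha\jb v^2}$. The Lebesgue measure of a set $Z$ is $|Z|$, and $B_r(u)$ is the
ball in $\R^3$ with center $u$ and radius $r$.

\section{Preliminaries}

Replacing $b$ by its even part does not change $Q(f,f)$. After multiplying $f$ by a constant, we may
therefore assume that $b$ is even and $\int_{\Sp^2}b\dif\sigma=1$. Set
$$
Q^+(u,w)(v):=\int_{\R^3}\!\int_{\Sp^2}u(v')w(v_*')B\dif\sigma\dif v_*,\qquad
\nu[u](v):=\int_{\R^3}|v-v_*|^\gamma u(v_*)\dif v_* ,
$$
and $Q(u,w):=Q^+(u,w)-\frac12(\nu[u]w+\nu[w]u)$. Both bilinear operators are symmetric, and
\begin{equation}\label{Weak}
\int_{\R^3}Q^+(u,w)\varphi\dif v=\int_{\R^6}\!\int_{\Sp^2}u(v)w(v_*)\varphi(v')B\dif\sigma\dif v\dif v_* .
\end{equation}
Let $Y:=\partial_t+v\cdot\nabla_x$. Its characteristics $t\mapsto(t,x+tv,v)$ will be called lines.
We put
$$
\cT u(t,x,v):=\int_0^tu(t-s,x-sv,v)\dif s .
$$

The next lemma is proved in Appendix \ref{A1}.

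\begin{lemma}\label{Gauss}
Let $\beta\geq\alpha>0$ and $\varphi\geq0$. With constants depending only on $\alpha$ and $B$,
$$
Q^+(\varphi E_\beta,E_\beta)(v)\preceq E_\beta(v)\int_{\R^3}\frac{\varphi(z)}{|z-v|}\dif z,
\qquad Q^+(E_\beta,E_\beta)(v)\preceq\jb vE_\beta(v).
$$
In particular, if $\beta\leq2\alpha$ and $Z\subset\R^3$ is a Borel set, then
\begin{equation}\label{Small}
Q^+(1_ZE_{3\alpha},E_\beta)\preceq\min\{1,|Z|^{2/3}\}E_\beta .
\end{equation}
\end{lemma}

\subsection{Smooth solutions and slab norms}

A \emph{smooth solution} on $[0,T]$ is a nonnegative solution of \eqref{BE} in
$C^\infty([0,T];\cS(\R^6))$. For a Borel function $u$ on $[0,T]\times\R^6$, $\Lambda\geq0$ and
$r\in[1,\infty]$, define
$$
u^\Lambda(x_1,v):=\sup_{t,x_2,x_3}\e^{-\Lambda t}|u(t,x,v)|,\qquad
[u]_{r,\Lambda}:=\int_{\R^3}\|u^\Lambda(\cdot,v)\|_{L^r(\R)}\dif v,\qquad[u]_r:=[u]_{r,0}.
$$
For $r=\infty$ we take the true supremum in $x_1$. Let $q:=1/\gamma\in(1,\infty]$. For $U\geq1$, set
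$$
m_U(v):=U^\gamma+\jb v^\gamma,\qquad\tn u_{U,\Lambda}:=[m_Uu]_{\infty,\Lambda}+[u]_{q,\Lambda},
\qquad\tn u:=\tn u_{1,0}.
$$

A particle crosses a slab in a time of order $1/|v_1|$. On average over the outcome of a collision,
this compensates for the growth of $B$. Estimates of this type are familiar from stationary problems
in a slab; see \cite{Ma}.

\begin{lemma}\label{Slab}
Let $\beta\in[0,1)$, $\Lambda\geq1$, and let $r,r_0\in[1,\infty]$ satisfy $1/r_0=1/r+\beta$. Then
$$
[\cT Q^+(u,w)]_{r,\Lambda}\leq C_\beta\Lambda^{\beta-1}\int_{\R^6}|v-v_*|^{\gamma-\beta}
\big\|u^\Lambda(\cdot,v)\,w^0(\cdot,v_*)\big\|_{L^{r_0}(\R)}\dif v\dif v_* .
$$
\end{lemma}

\begin{proof}
For any $h$ we have
$(\cT h)^\Lambda(x_1,v)\leq\int_0^\infty\e^{-\Lambda s}h^\Lambda(x_1-sv_1,v)\dif s$.
Young's inequality in $x_1$ gives
\begin{equation}\label{Young}
\|(\cT h)^\Lambda(\cdot,v)\|_{L^r}\leq\Lambda^{\beta-1}|v_1|^{-\beta}\|h^\Lambda(\cdot,v)\|_{L^{r_0}} .
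\end{equation}
Take $h=Q^+(u,w)$, so that $h^\Lambda\leq Q^+(u^\Lambda,w^0)$. Apply Minkowski's inequality and
integrate in $v$, with the change of variables that gives \eqref{Weak}. Since $\sigma_1$ is uniformly
distributed on $[-1,1]$ and $\beta<1$,
$$
\int_{\Sp^2}|v_1'|^{-\beta}\dif\sigma\leq C_\beta|v-v_*|^{-\beta}.
$$
The claim follows.
\end{proof}

\begin{corollary}
For $\Lambda,U\geq1$, with constants depending only on $B$,
\begin{align}
[\cT Q^+(u,w)]_{\infty,\Lambda}&\preceq\Lambda^{\gamma-1}
\min\big\{[u]_{\infty,\Lambda}[w]_q,\ [u]_{q,\Lambda}[w]_\infty\big\},\label{B1}\\
\tn{\cT Q^+(u,w)}_{U,\Lambda}&\preceq\Lambda^{\gamma-1}\tn u_{U,\Lambda}\tn w,\label{B2}\\
\tn{\cT(\nu[u]w)}_{1,\Lambda}&\preceq\Lambda^{-1}\tn u_{1,\Lambda}\tn{\jb vw}.\label{B3}
\end{align}
\end{corollary}

\begin{proof}
We may assume $u,w\geq0$. Estimate \eqref{B1} is Lemma \ref{Slab} with $\beta=\gamma$ and $r=\infty$.
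Conservation of energy gives
$$
m_UQ^+(u,w)\preceq Q^+(m_Uu,w)+Q^+(u,\jb v^\gamma w).
$$
Hence \eqref{B1} bounds the first part of the norm in \eqref{B2}. For the second part, use Lemma
\ref{Slab} with $\beta=0$, $r=q$ and $|v-v_*|^\gamma\leq\jb v^\gamma+\jb{v_*}^\gamma$, and put the
weighted factor in $L^\infty(\R)$. Finally, \eqref{B3} follows from \eqref{Young} with $\beta=0$ and
\begin{equation}\label{Nu}
\e^{-\Lambda t}\nu[u]\leq2\jb v^\gamma[\jb v^\gamma u]_{\infty,\Lambda}.
\end{equation}
\end{proof}

Fix $0\leq f_0\in\cS(\R^6)$. For $f\geq0$, let $\cI f\geq0$ be the solution, obtained by integrating
along lines, of
$$
Yu+\nu[f]u=Q^+(f,f),\qquad u(0)=f_0 .
$$
Let $\varpi:=(1+|v|^2+|x-tv|^2)^{1/2}$.

\begin{lemma}\label{Iter}
Let $f^{(0)}\geq0$ satisfy $[\varpi^kf^{(0)}]_\infty<\infty$ for all $k$, and let
$f^{(n+1)}:=\cI f^{(n)}$. If $\sup_n[f^{(n)}]_q<\infty$, then \eqref{BE} has a smooth solution $f$ on
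$[0,T]$, and $[\varpi^k(f^{(n)}-f)]_\infty\to0$ for all $k$. For small $T$ the hypothesis holds with
$f^{(0)}=0$.
\end{lemma}

\begin{proof}
Write $|u|_{k,\Lambda}:=[\varpi^ku]_{\infty,\Lambda}$. The weight $\varpi$ is constant along lines,
and $\varpi^2$ is a collision invariant. Thus $\varpi^k(v)\leq2^k(\varpi^k(v')+\varpi^k(v_*'))$, and
\eqref{B1} gives
\begin{equation}\label{Tame}
|\cI f|_{k,\Lambda}\leq C_k+C_k\Lambda^{\gamma-1}[f]_q\,|f|_{k,\Lambda}.
\end{equation}
Taking $\Lambda$ large, we find $\sup_n|f^{(n)}|_{k,0}<\infty$ for each $k$.

Since $\jb x\preceq(1+T)\varpi$, we have $[u]_{q,\Lambda}\preceq(1+T)^2|u|_{2,\Lambda}$. By \eqref{B1}
and \eqref{Nu}, for $k\geq2$,
\begin{equation}\label{Lin}
\big|\cT Q^+(|u|,|w|)\big|_{k,\Lambda}+\big|\cT(\nu[|u|]\,|w|)\big|_{k,\Lambda}
\leq C_{k,T}\Lambda^{\gamma-1}|u|_{k,\Lambda}|w|_{k+1,0}.
\end{equation}
For $n\geq1$, the difference $u_n:=f^{(n+1)}-f^{(n)}$ vanishes at $t=0$ and solves
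$$
Yu_n+\nu[f^{(n)}]u_n=Q^+(u_{n-1},f^{(n)}+f^{(n-1)})-\nu[u_{n-1}]f^{(n)} .
$$
As $\nu[f^{(n)}]\geq0$, estimate \eqref{Lin} gives $|u_n|_{k,\Lambda}\leq\frac12|u_{n-1}|_{k,\Lambda}$
for large $\Lambda$. So the iterates converge in all these norms. The limit $f\geq0$ solves
\eqref{BE} along lines, for almost every $v$.

For $h=(y,z)\in\R^6$ with $|h|\leq1$, let $\tau_hf(t,x,v):=f(t,x+y+tz,v+z)$. These maps commute with
$Y$, $Q^+$ and $\nu$, and they are uniformly bounded in $|\cdot|_{k,\Lambda}$. By the discrete
Leibniz rule, $u:=(\tau_{h_1}-1)\cdots(\tau_{h_N}-1)f$ solves
$$
Yu+\nu[f]u=Q^+(u,f+\tilde f)-\nu[u]\tilde f+\mathcal R,\qquad\tilde f:=\tau_{h_1}\cdots\tau_{h_N}f .
$$
Here $\mathcal R$ is a sum of gain and loss terms whose two arguments are translated differences of
$f$, of complementary orders less than $N$. Induction on $N$ and \eqref{Lin} give
$|u|_{k,0}\leq C_{k,N}|h_1|\cdots|h_N|$. Hence all derivatives of $f(t)$ are integrable against all
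polynomial weights, uniformly in $t$. So $f(t)$ is bounded in $\cS(\R^6)$, and the equation gives
smoothness in $t$.

For the last statement, take $k=2$ and $\Lambda=1/T\geq1$ in \eqref{Tame}. This gives
$|\cI f|_{2,0}\leq C+CT^{1-\gamma}|f|_{2,0}^2$, so the iterates are bounded when $T$ is small.
\end{proof}

\begin{lemma}\label{Super}
Let $f^1,f^2$ be smooth solutions on $[0,T]$, and let $g_y(t,x,v):=f^1(t,x,v)+f^2(t,x-y,v)$. For
large $|y|$ there is a smooth solution $f_y$ on $[0,T]$ with datum $g_y(0)$, and $\tn{f_y-g_y}\to0$
as $|y|\to\infty$.
\end{lemma}

\begin{proof}
The error $e_y:=Yg_y-Q(g_y,g_y)=-2Q(f^1,f^2(\cdot-y))$ tends to $0$ in $C([0,T];\cS)$, while
$\tn{\jb vg_y}$ stays bounded. If $f=g_y+u\geq0$, then $\hat u:=\cI f-g_y$ vanishes at $t=0$ and solves
$$
Y\hat u+\nu[f]\hat u=Q^+(u,2g_y+u)-\nu[u]g_y-e_y .
$$
By \eqref{B2} and \eqref{B3}, there is a $\Lambda$ independent of $y$ such that
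$\tn{\hat u}_{1,\Lambda}\leq\frac12\tn u_{1,\Lambda}+\tn{e_y}$ whenever $\tn u\leq1$. For large $|y|$,
the iterates starting from $g_y$ therefore satisfy $\tn{f^{(n)}-g_y}_{1,\Lambda}\leq2\tn{e_y}$.
Now apply Lemma \ref{Iter}.
\end{proof}

\subsection{Evaporative cooling}

We use the following classical facts on the homogeneous equation $\partial_tG=Q(G,G)$ under
\eqref{Ker}; see \cite{Ar1,Vi}. Let the datum be nonnegative and bounded by a Gaussian.
Then there is a unique global solution that conserves mass, momentum and energy. It is the limit in
$L^1$ of the solutions for the kernels $B1_{\{|v|^2+|v_*|^2\leq k\}}$ as $k\to\infty$. If it is not
zero, it converges weakly in $L^1$, as $t\to\infty$, to the Maxwellian with the same mass, momentum
and energy.

We also need a finite-time version of the Gaussian bounds of Gamba, Panferov and Villani \cite{GPV}.
A short proof is in Appendix \ref{A2}.

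\begin{lemma}\label{Hom}
For $K_0,\alpha_0,T>0$ there are $K,\alpha>0$ such that $0\leq G(0)\leq K_0E_{\alpha_0}$ implies
$G(t)\leq KE_\alpha$ for all $t\in[0,T]$.
\end{lemma}

By Lemma \ref{Gauss}, the value of $Q^+(G,G)$ at any given point is unchanged if $G$ is modified on a
null set. We can therefore use the version of $G$ that solves the equation for every $v$.

Fix $G_0\in C_c^\infty(\R^3)$ with $0\leq G_0\leq1$ and $\int G_0=1$. A \emph{protocol} is a finite
list of times $0<t_1<\dots<t_m$ and thresholds $V_1,\dots,V_m\in\R$. For $\mu\in[0,1]$, let
$G(t,\mu,v)$ be the right-continuous function of $t$ defined by
$$
G(0)=\mu G_0,\qquad\partial_tG=Q(G,G)\ \text{ for }t\neq t_i,\qquad
G(t_i)=1_{\{v_1\leq V_i\}}G(t_i-).
$$

\begin{lemma}\label{Cool}
For every $r>0$ there are a protocol and a point $\bar u\in\R^3$ such that
\begin{equation}\label{Cold}
\int_{B_r(\bar u)}G(t,1,v)\dif v\geq\tfrac14\quad\text{for all }t\geq t_m .
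\end{equation}
For every $T>0$ there are $K,\alpha>0$ such that, for $t\leq T$ and $\mu,\mu'\in[0,1]$,
\begin{equation}\label{Lip}
G(t,\mu,v)\leq KE_{6\alpha}(v),\qquad|G(t,\mu,v)-G(t,\mu',v)|\leq K|\mu-\mu'|E_{6\alpha}(v).
\end{equation}
\end{lemma}

\begin{proof}
Let $\kappa$ be large, and let $P_\kappa$ be the probability that a standard normal variable exceeds
$\kappa$. Suppose that the first $i-1$ cuts have been chosen. Let $\rho$ be the present mass of
$G(\cdot,1,\cdot)$, let $u$ be its mean velocity, and let $\cE:=\int|v-u|^2G\dif v$. Put
$$
V_i:=u_1+\kappa\big(\cE/(3\rho)\big)^{1/2}.
$$
The limiting Maxwellian gives mass $P_\kappa\rho$ to $\{v_1>V_i\}$. So we may choose $t_i$ so late
that the cut removes a mass between $P_\kappa\rho/2$ and $2P_\kappa\rho$. The removed particles have
$|v-u|^2\geq\kappa^2\cE/(3\rho)$, and recentering can only decrease the second moment. The new values
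therefore satisfy
$$
\rho^{\rm new}\geq(1-2P_\kappa)\rho,\qquad\cE^{\rm new}\leq(1-\kappa^2P_\kappa/6)\cE .
$$
Choose $m$ with $\frac18\leq mP_\kappa\leq\frac14$. After $m$ cuts the mass is at least $\frac12$, and
$\cE$ is at most $\e^{-\kappa^2/48}$ times its initial value. The mass, the mean velocity and $\cE$
are constant afterwards. For large $\kappa$, Chebyshev's inequality gives \eqref{Cold}.

Applying Lemma \ref{Hom} at most $m+1$ times, we obtain $G\leq KE_{7\alpha}$ on $[0,T]$ for some
$K,\alpha>0$ independent of $\mu$. Between the cuts, $h:=G(\cdot,\mu,\cdot)-G(\cdot,\mu',\cdot)$ satisfies
$$
\partial_t|h|\leq2KQ^+(E_{7\alpha},|h|)+K\nu[|h|]E_{7\alpha}\preceq\|h/E_{6\alpha}\|_{L^\infty}E_{6\alpha},
$$
by Lemma \ref{Gauss}. The cuts do not increase $|h|$. Gronwall's inequality gives \eqref{Lip}.
\end{proof}

\subsection{A velocity filter}

In this subsection $(y,\xi)\in\R^2$ stands for the line $t\mapsto y+t\xi$ in the plane. The lemma
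below is a smooth and one-sided form of the constructions in \cite{Da,Fa}. Part (ii) says that only a
few exceptional lines pass through any given later point.

\begin{lemma}\label{Filter}
Let $V\in\R$, $R\geq1$ and $\eta>0$. There are a function $0\leq a\in C^\infty(\R^2)$, vanishing for
$|t|\geq\eta$, and a closed set $N\subset\R^2$ with the following properties.
\begin{enumerate}[\rm(i)]
\item If $|\xi|\leq R$ and $(y,\xi)\notin N$, then
$$
\Big|\exp\Big(-\int_\R a(t,y+t\xi)\dif t\Big)-1_{\{\xi\leq V\}}\Big|\leq\eta .
$$
\item For all $y\in\R$ and $t\geq\eta$, we have $|\{\xi:(y-t\xi,\xi)\in N\}|\leq\eta$.
\end{enumerate}
\end{lemma}

\begin{proof}
After a shear of the plane and an increase of $R$, we may assume $V=0$. Let $n$ be a large integer,
$\xi_k:=-kR/n$ and $\ell:=2Rn^{-n}$. Define a finite union of segments in the $(t,y)$-plane by
$$
\Gamma:=\Big\{\sum_{k=1}^nj_kn^{-k}(1,\xi_k):\ j_k\in\{0,\dots,n-1\}\Big\}+\{0\}\times[-\ell,0].
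$$
The line $(y,\xi)$ meets $\Gamma$ if and only if $-y$ belongs to
$$
\Sigma_\xi:=\Big\{\sum_{k=1}^nj_kn^{-k}d_k:\ j_k\in\{0,\dots,n-1\}\Big\}+[0,\ell],\qquad d_k:=\xi-\xi_k .
$$

Let $0<\xi\leq R$. Then $\xi<d_1<\dots<d_n\leq2R$, and $[0,\ell]\supset[0,n^{-n}d_n]$. Adding the
$k$-th progression to $[0,n^{-k}d_k]$ produces $[0,n^{1-k}d_k]$. For $k\geq2$ this contains
$[0,n^{1-k}d_{k-1}]$. By downward induction on $k$,
\begin{equation}\label{Full}
\Sigma_\xi\supset[0,\xi].
\end{equation}

Now let $-R\leq\xi\leq0$. Then all $|d_i|\leq R$, and $|d_k|\leq R/n$ for some $k$. The $k$-th term
ranges over an interval of length at most $Rn^{-k}$. So does the sum of all later terms. Also
$\ell\leq2Rn^{-k}$. Hence the closed $\ell/2$-neighborhood of $\Sigma_\xi$ is covered by $n^{k-1}$
intervals of length $6Rn^{-k}$, and its measure is at most $6R/n$.

Put $\varrho:=n^{-1/2}$ and $\Gamma':=\Gamma+\{0\}\times\varrho\Z$. Let $a_0\geq0$ be smooth,
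$\varrho$-periodic in $y$, equal to a positive constant near $\Gamma'$, and supported within distance
$\ell/(2+2R)$ of $\Gamma'$. By \eqref{Full}, every line with $\varrho\leq\xi\leq R$ meets $\Gamma'$.
After multiplying $a_0$ by a large constant, its integral along all these lines exceeds $|\log\eta|$.
Let $N_0$ consist of the lines with $0\leq\xi\leq\varrho$, together with the lines with
$-R\leq\xi\leq0$ that meet the support of $a_0$. Then $(a_0,N_0)$ satisfies (i). The set $N_0$ is
closed and $\varrho$-periodic in $y$, and for large $n$,
$$
\varrho^{-1}\big|N_0\cap([0,\varrho]\times\R)\big|\leq(1+6R^2)n^{-1/2}<\eta/2 .
$$
Thus $1_{N_0}\leq\psi$ for a smooth function $\psi$ that is $\varrho$-periodic in $y$, compactly
supported in $\xi$, and satisfies $\varrho^{-1}\int_0^\varrho\!\int_\R\psi\dif\xi\dif y<\eta/2$.
Expand $\psi$ in a Fourier series in $y$. The Riemann--Lebesgue lemma gives an $s_0$ such that
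$$
\sup_y\int_\R\psi(y-s\xi,\xi)\dif\xi\leq\eta\quad\text{for all }s\geq s_0 .
$$
Finally, take $a(t,y):=\lambda a_0(\lambda t,\lambda y)$ and $N:=\{(y,\xi):(\lambda y,\xi)\in N_0\}$,
with $\lambda$ so large that $\lambda\eta\geq s_0$ and $a$ vanishes for $|t|\geq\eta$.
\end{proof}

\section{Norm inflation and loss of $L^p$-integrability}

We write $\|u\|_{1,2}:=\int_{\R^6}\jb v^2|u|\dif x\dif v$. Our class of weak solutions is the following.

\begin{definition}
Let $f_0\geq0$ and $\|f_0\|_{1,2}<\infty$. A nonnegative $f\in C([0,T];L^1(\R^6))$ is an admissible
solution of \eqref{BE} if
\begin{enumerate}[\rm(i)]
\item along almost every line, $Q^+(f,f)$ and $\nu[f]f$ are integrable and \eqref{BE} holds in
integrated form;
\item $\|f(t)\|_{1,2}\leq\|f_0\|_{1,2}$ for all $t\in[0,T]$.
\end{enumerate}
\end{definition}

Smooth solutions are admissible. By \cite{DL}, every datum with
$\cN(f_0)+\int|x|^2f_0<\infty$ has a global renormalized solution, and that solution is admissible.
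The next statement is a version of the weak--strong stability principle of Lions \cite{Li}.

\begin{proposition}\label{Stab}
Let $0\leq g\in C^1([0,T];\cS(\R^6))$ and $e:=Yg-Q(g,g)$. Every admissible solution $f$ on $[0,T]$ satisfies
$$
\sup_{t\leq T}\|f(t)-g(t)\|_{1,2}\leq3\Big(\|f_0-g(0)\|_{1,2}+\int_0^T\!\|e\|_{1,2}\dif t\Big)
\exp\Big(8\int_0^T\!\sup_x\int_{\R^3}\jb v^3g\dif v\dif t\Big).
$$
In particular, a smooth solution is the only admissible solution with its datum.
\end{proposition}

\begin{proof}
Let $h:=(g-f)^+\leq g$. Since $f\geq g-h\geq0$, we have $Q^+(g,g)-Q^+(f,f)\leq2Q^+(g,h)$. On the set
$\{g>f\}$ we have $\nu[f]f-\nu[g]g\leq\nu[|f-g|]g-\nu[g]h$. Hence, along almost every line,
$$
Yh\leq2Q^+(g,h)-\nu[g]h+\nu[|f-g|]g+|e|\leq2Q(g,h)+2\nu[|f-g|]g+|e| .
$$
Multiply by $\jb v^2$ and integrate. The term $Q(g,h)$ drops out. With
$k(t):=\sup_x\int\jb v^3g\dif v$ we get
$$
\|h(t)\|_{1,2}\leq\|f_0-g(0)\|_{1,2}+\int_0^t\big(4k\|f-g\|_{1,2}+\|e\|_{1,2}\big)\dif s .
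$$
Since $|f-g|=2h+f-g$, property (ii) of $f$ and the equation for $g$ give
$$
\|f(t)-g(t)\|_{1,2}\leq2\|h(t)\|_{1,2}+\|f_0-g(0)\|_{1,2}+\int_0^t\|e\|_{1,2}\dif s .
$$
Gronwall's inequality finishes the proof.
\end{proof}

Our two main results are as follows.

\begin{theorem}\label{Main}
Assume \eqref{Ker}, and let $\eps\in(0,1)$.
\begin{enumerate}[\rm(i)]
\item Let $1<p<6/(3+\gamma)$. There is a smooth solution $f$ of \eqref{BE} on $[0,1]$, with datum
$f_0\in C_c^\infty(\R^6)$ vanishing for $|v|\geq\eps$, such that
$$
\cN(f_0)+\|f_0\|_p\leq\eps,\qquad\|f(t)\|_p\geq1/\eps\quad\text{for all }t\in[\eps,1].
$$
\item Let $1<p\leq\infty$. There are $T\in(0,\eps]$ and a smooth solution $f$ of \eqref{BE} on $[0,T]$,
with datum $f_0\in C_c^\infty(\R^6)$, such that
$$
\cN(f_0)+\|f_0\|_p\leq\eps,\qquad\|f(T)\|_p\geq1/\eps .
$$
\end{enumerate}
\end{theorem}

Let $\cX_p$ be the cone of nonnegative functions for which the norm
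$\|f_0\|_p+\int(1+|x|^2+|v|^2)|f_0|$ is finite. It is a complete metric space. For $p>1$, the existence
theorem of \cite{DL} applies to all its elements.

\begin{theorem}\label{Loss}
Assume \eqref{Ker}.
\begin{enumerate}[\rm(i)]
\item Let $1<p<6/(3+\gamma)$. There is a datum $0\leq f_0\in C^\infty\cap L^p$, vanishing for
$|v|\geq1$ and with $\cN(f_0)<\infty$, which has exactly one admissible solution $f$ on $[0,1]$, and
$$
f(t)\notin L^p(\R^6)\quad\text{for every }t\in(0,1].
$$
\item Let $1<p<3$. For all $f_0$ in a dense $G_\delta$ subset of $\cX_p$, every admissible solution on
any interval $[0,T]$ satisfies
$$
\sup_{t\leq T}\|f(t)\|_{L^p(O\times\R^3)}=\infty\quad\text{for every nonempty open set }O\subset\R^3 .
$$
\end{enumerate}
\end{theorem}

Both theorems follow by scaling and superposition from one construction.

\begin{proposition}\label{Ratio}
Let $p\in(1,\infty]$ and $A\geq1$. There are $T>0$ and a smooth solution $f$ on $[0,T]$, with nonzero
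datum $f_0\in C_c^\infty(\R^6)$, such that
$$
\|f(t)\|_p\geq A\|f_0\|_p\quad\text{for all }t\in[T/A,T].
$$
\end{proposition}

\subsection{Proof of Proposition \ref{Ratio}}

Choose $r>0$ with $|B_r|^{1/p-1}\geq128A$. Take the protocol of Lemma \ref{Cool}, put
$T:=A(t_m+1)$, and let $\alpha$ be as in \eqref{Lip}. Four more parameters will be fixed, in the order
$$
\eta\in(0,1)\text{ small},\qquad\Lambda\text{ large},\qquad\delta\in(0,1)\text{ small},\qquad U\text{ large}.
$$
In this subsection, constants $K,K_0,K_1$ depend on none of these four. Constants $C$ may depend on
$\eta$, but not on $\Lambda,\delta,U$. Fix $\chi\in C_c^\infty((-2,2))$ with $0\leq\chi\leq1$ and
$\chi=1$ on $[-1,1]$.

\medskip
\noindent\textbf{The absorber.}
Choose $R\geq1$ with $\e^{-\alpha R^2}\leq\eta$, and put
$$
H:=\max\{2T/\alpha,\ RT,\ 1/\eta\}.
$$
Choose $\eta'>0$ so small that $4mR^2\eta'\leq\eta^{3/2}$ and that the intervals
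$[t_i-\eta',t_i+\eta']$ are disjoint and contained in $(0,t_m+1)$. Let $J$ be their union, so that
$|J|\leq\eta$. Let $a_i,N_i$ be given by Lemma \ref{Filter} for $(V_i,R,\eta')$, and set
$$
a(t,x_1):=\chi\Big(\frac{x_1}{3H}\Big)\sum_{i=1}^ma_i(t-t_i,x_1)\in C_c^\infty((0,T)\times\R).
$$
Let $Z$ be the set of $(t,x,v)$ with $|v|\leq R$ such that either $t\in J$, or
$(x_1-(t-t_i)v_1,v_1)\in N_i$ for some $i$ with $t_i<t$. By Lemma \ref{Filter}(ii), its sections
$Z_{t,x}\subset\R^3$ have measure at most $\eta^{3/2}$ when $t\notin J$. Thus
\begin{equation}\label{Zeta}
\min\{1,|Z_{t,x}|^{2/3}\}\leq\zeta(t):=\eta+1_J(t),\qquad\int_0^T\zeta\dif t\leq K\eta .
\end{equation}

\medskip
\noindent\textbf{The gas.}
Put $L:=\delta U^{1-\gamma}$. Since $\gamma<1$, we may assume that $L\geq H$ and $U\geq R$. Since
$\gamma\geq0$, we have $L/U\leq\delta$. Let $\Omega_k:=[-kH,kH]\times[-kL,kL]^2$ and
$$
\mu(x):=\chi(x_1/H)\chi(x_2/L)\chi(x_3/L),\qquad g(t,x,v):=G(t,\mu(x),v).
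$$
By \eqref{Lip}, $g$ is Lipschitz along each line between the cuts. There it satisfies $Yg=Q(g,g)+e$, and
\begin{equation}\label{Gas}
g+Q^+(g,g)+H|e|\leq K1_{\Omega_2}(x)E_{5\alpha}(v).
\end{equation}
We shall measure errors with the weights
$$
\omega(x):=\e^{-|x_1|/H-|x_2|/L},\qquad W(t,x,v):=\omega(x)E_{\alpha(2-t/T)}(v).
$$
The choice of $H$ gives $\omega(x-sv)\leq\omega(x)\exp(\alpha s\jb v^2/(2T))$ for $s\geq0$.
Consequently, for $0\leq s\leq t\leq T$,
\begin{equation}\label{Wei}
1_{\Omega_2}(x-sv)E_{5\alpha}\leq K\omega(x)E_{4\alpha},\qquad
W(t-s,x-sv,v)\leq\e^{-\alpha s\jb v^2/(2T)}W(t,x,v).
\end{equation}

\medskip
\noindent\textbf{The beam.}
Fix $0\leq\Phi\in C_c^\infty((-1,1)\times(1,2)\times(-1,1))$ with
$\int\Phi(z)|(z_2,z_3)|^\gamma\dif z=1$. Let $\Phi_U(v):=U^{-2}\Phi(v_1,v_2/U,v_3/U)$ and
$$
\bar D(t,x,v):=U^{-\gamma}\,a\Big(t-\frac{x_2}{v_2},\,x_1-\frac{x_2v_1}{v_2}\Big)\,
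\chi\Big(\frac{x_3-x_2v_3/v_2}{6L}\Big)\,\Phi_U(v).
$$
The arguments of $a$ and $\chi$ record the time and place at which the line crosses $\{x_2=0\}$.
Hence $Y\bar D=0$. Moreover $\bar D(0)\in C_c^\infty(\R^6)$, and for $t\in[0,T]$,
\begin{equation}\label{Beam}
\bar D\leq CU^{-\gamma}1_{\{|x_1|\leq6H+T\}}\Phi_U(v),\qquad
\|\bar D(0)\|_1\leq CU^{1-\gamma}L=CL^2/\delta .
\end{equation}

\medskip

Our datum is
$$
f_0:=g(0)+\bar D(0).
$$
We split the unknown into the gas $F$, the beam $D$ and the scattered particles $S$. Given nonnegative
$F,D,S$ with sum $f$, define nonnegative $\hat F,\hat D,\hat S$ by
\begin{align*}
Y\hat F+\nu[f]\hat F&=Q^+(F,F),&\hat F(0)&=g(0),\\
Y\hat D+\nu[f]\hat D&=0,&\hat D(0)&=\bar D(0),\\
Y\hat S+\nu[f]\hat S&=Q^+(D,2F+D)+Q^+(S,2F+2D+S),&\hat S(0)&=0 .
\end{align*}
Then $\hat F+\hat D+\hat S=\cI f$. Let $\sK$ be the set of triples of nonnegative Borel functions on
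$[0,T]\times\R^6$ such that
\begin{gather}
|F-g|\leq K_0\,\omega E_{3\alpha}1_Z+\phi(t)W,\qquad\phi(t):=\eta^{1/2}\e^{2K_1t},\label{K1}\\
(1-\delta^{1/3})\bar D\leq D\leq\bar D,\label{K2}\\
\tn S_{U,\Lambda}\leq\delta\e^{-\Lambda T}.\label{K3}
\end{gather}
The next three lemmas show that $\sK$ is invariant under $(F,D,S)\mapsto(\hat F,\hat D,\hat S)$.
We begin with the gas.

\begin{lemma}\label{LemF}
There are $K_0,K_1\geq1$ such that the following holds whenever $\phi(T)\leq1/(4K_1)$. If $F$ satisfies
\eqref{K1} and
\begin{equation}\label{Abs}
|\nu[D+S]-a|\leq\eta/T\quad\text{for }t\in[0,T],\ x\in\Omega_3,\ |v|\leq R,
\end{equation}
then $\hat F$ satisfies \eqref{K1}.
\end{lemma}

\begin{proof}
Fix $(t,x,v)$. In this proof $u(s)$ denotes the value of a function $u$ at $(s,x-(t-s)v,v)$. Put
$$
\Pi(s):=\prod_{i:\,s<t_i\leq t}1_{\{v_1\leq V_i\}},\qquad
\tilde\Pi(s):=\exp\Big(-\int_s^t\nu[D+S]\Big).
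$$
Duhamel's formula reads
\begin{align*}
\hat F(t)&=\tilde\Pi(0)\e^{-\int_0^t\nu[F]}g(0)+\int_0^t\tilde\Pi(s)\e^{-\int_s^t\nu[F]}Q^+(F,F)(s)\dif s,\\
g(t)&=\Pi(0)\e^{-\int_0^t\nu[g]}g(0)+\int_0^t\Pi(s)\e^{-\int_s^t\nu[g]}\big(Q^+(g,g)+e\big)(s)\dif s .
\end{align*}
All the damping factors lie in $[0,1]$. With $h:=|F-g|$, we get $|\hat F-g|\leq I_1+I_2+I_3$, where
\begin{align*}
I_1&:=|\tilde\Pi-\Pi|(0)\,g(0)+\int_0^t|\tilde\Pi-\Pi|(s)\,Q^+(g,g)(s)\dif s,\\
I_2&:=\big(g(0)+\cT Q^+(g,g)\big)\,\cT\nu[h]+\cT|e|,\\
I_3&:=\cT Q^+(h,2g+h).
\end{align*}

We first estimate $I_1$. Only times $s$ with $x-(t-s)v\in\Omega_2$ contribute. Take such an $s$, and
suppose that $|v|\leq R$, $(t,x,v)\notin Z$ and $s\notin J$. Since $L\geq H\geq RT$, the line stays in
$\Omega_3$ during $[0,T]$. By \eqref{Abs}, $\tilde\Pi(s)$ is within $\eta$ of $\exp(-\int_s^ta)$. As
$s,t\notin J$,
$$
\int_s^ta=\sum_{i:\,s<t_i\leq t}\int_\R a_i(\tau,y_i+\tau v_1)\dif\tau,\qquad y_i:=x_1-(t-t_i)v_1 ,
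$$
and $(y_i,v_1)\notin N_i$ for these $i$. Lemma \ref{Filter}(i) gives
$|\tilde\Pi-\Pi|(s)\leq\eta+m\eta'\leq2\eta$. In all other cases we use $|\tilde\Pi-\Pi|\leq1$. Recall
that $0\notin J$, that $|J|\leq\eta$, and that $E_{4\alpha}\leq\eta E_{3\alpha}$ for $|v|>R$.
By \eqref{Gas} and \eqref{Wei},
$$
I_1\leq K_0\,\omega E_{3\alpha}1_Z+K\eta W .
$$
This estimate does not use \eqref{K1}, and it determines $K_0$.

For $I_2$ and $I_3$ we use only that $\phi$ is increasing and $\phi\leq1$. By \eqref{K1} and
\eqref{Zeta}, we have $\nu[h]\leq K\jb v(\zeta+\phi)$. Since $H\geq1/\eta$, \eqref{Gas} and \eqref{Wei} give
$$
I_2\leq KW\Big(\eta+\int_0^t\phi\dif s\Big).
$$
Next, at a time $s$, let $\beta:=\alpha(2-s/T)\in[\alpha,2\alpha]$. Then
$2g+h\leq KE_{3\alpha}+\phi E_\beta\leq KE_\beta$. By Lemma \ref{Gauss},
\begin{align*}
Q^+(h,2g+h)&\leq K\omega\big(Q^+(1_ZE_{3\alpha},E_\beta)+\phi\,Q^+(E_\beta,E_{3\alpha})
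+\phi^2Q^+(E_\beta,E_\beta)\big)\\
&\leq K\big(\zeta+\phi+\phi^2\jb v\big)W .
\end{align*}
The second inequality in \eqref{Wei} shows that $\cT(\jb vW)\leq KW$. Therefore
$$
I_3\leq KW\Big(\eta+\int_0^t\phi\dif s+\phi(t)^2\Big).
$$

Adding the three estimates, we obtain
$$
|\hat F-g|\leq K_0\,\omega E_{3\alpha}1_Z+K_1W\Big(\eta+\phi(t)^2+\int_0^t\phi\dif s\Big),
$$
which determines $K_1$. With our choice of $\phi$ we have $K_1\int_0^t\phi\leq\phi(t)/2$, and
$K_1(\eta+\phi^2)\leq2K_1\phi^2\leq\phi/2$.
\end{proof}

We now fix $\eta$ so small that $\phi(T)\leq1/(4K_1)$ and
\begin{equation}\label{Eta}
K_0\eta+\phi(T)\int_{\R^3}E_\alpha\dif v\leq\tfrac18 .
\end{equation}
By \eqref{Gas} and \eqref{Beam}, every $(F,D,S)\in\sK$ satisfies
\begin{equation}\label{Size}
F\leq K\omega E_\alpha,\qquad\tn F+\tn D+\tn S\leq C .
\end{equation}
Next we treat the scattered particles.

\begin{lemma}\label{LemS}
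There is a $\Lambda\geq1$ such that, for every $\delta\in(0,1)$ and all sufficiently large $U$, the
function $\hat S$ satisfies \eqref{K3} whenever $(F,D,S)\in\sK$.
\end{lemma}

\begin{proof}
By \eqref{B2} and \eqref{Size}, we can fix $\Lambda$ so that
$$
\tn{\cT Q^+(S,2F+2D+S)}_{U,\Lambda}\leq C\Lambda^{\gamma-1}\tn S_{U,\Lambda}\leq\tfrac12\delta\e^{-\Lambda T}.
$$
For the other source term, fix $\beta\in(\gamma,1)$. We apply Lemma \ref{Slab} twice with
$r_0=1/\beta$: once with $r=\infty$ and exponent $\beta$, and once with $r=q$ and exponent
$\beta-\gamma$. Both $m_U(v')$ and $|v-v_*|^\gamma$ are bounded by a multiple of $m_U(v)+m_U(v_*)$.
When $v$ is in the support of $\Phi_U$, this sum is at most $CU^\gamma\jb{v_*}^\gamma$. Using
\eqref{Beam} and \eqref{Size}, we find
$$
\tn{\cT Q^+(D,2F+D)}_{U,\Lambda}\leq C\int_{\R^6}|v-v_*|^{\gamma-\beta}\,\Phi_U(v)\,
\jb{v_*}^\gamma\big(E_\alpha+U^{-\gamma}\Phi_U\big)(v_*)\dif v\dif v_* .
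$$
Since $-1<\gamma-\beta<0$, we have for every $v_*$
$$
\int_{\R^3}|v-v_*|^{\gamma-\beta}\Phi_U(v)\dif v\leq\frac CU\int_U^{2U}|v_2-v_{*2}|^{\gamma-\beta}\dif v_2
\leq CU^{\gamma-\beta}.
$$
The remaining integral in $v_*$ is at most $C$. So this source term has norm at most
$CU^{\gamma-\beta}$, which tends to zero as $U\to\infty$.
\end{proof}

It remains to check that the beam survives and produces the absorber $a$.

\begin{lemma}\label{LemD}
If $\delta$ is small and $U$ is then large enough, every $(F,D,S)\in\sK$ satisfies \eqref{Abs}, and
$\hat D$ satisfies \eqref{K2}.
\end{lemma}

\begin{proof}
For $|v|\leq3U$, estimates \eqref{Size} and \eqref{K3} give
\begin{equation}\label{NuFS}
\nu[F]\leq KU^\gamma\e^{-|x_2|/L},\qquad\nu[S]\leq3\delta .
\end{equation}
For fixed $x$ and $v_2\in[U,2U]$, the factor $\chi$ in $\bar D$ confines $v_3/U$ to an interval of
length at most $48L/|x_2|$. Hence, for $|v|\leq3U$,
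$$
\nu[D]\leq C\min\{1,L/|x_2|\}\leq C(L/|x_2|)^{1/2}.
$$
On a line where $\bar D\neq0$, we have $|v|\leq3U$ and $|x_2|\geq U|t-t_*|$ for some $t_*\in(0,T)$.
Along such a line,
$$
\int_0^T\nu[f]\dif t\leq KU^{\gamma-1}L+C(L/U)^{1/2}+3T\delta\leq C\delta^{1/2}.
$$
For small $\delta$ this is at most $\delta^{1/3}$. Since $\hat D=\bar D\exp(-\cT\nu[f])$, we obtain
\eqref{K2} for $\hat D$.

Now let $x\in\Omega_3$, and let $z$ be in the support of $\Phi_U$. Then $|x_2/z_2|\leq3\delta$,
$|z_1|\leq1$ and $|x_3-x_2z_3/z_2|\leq6L$. It follows that
$$
|\bar D(t,x,z)-U^{-\gamma}a(t,x_1)\Phi_U(z)|\leq C\delta U^{-\gamma}\Phi_U(z).
$$
For $|v|\leq R$, the numbers $U^{-\gamma}|v-z|^\gamma$ and $|(z_2,z_3)/U|^\gamma$ differ by at most
$C/U$. By the normalization of $\Phi$, we get $|\nu[\bar D]-a|\leq C(\delta+1/U)$. Together with
\eqref{K2} and \eqref{NuFS}, this gives
$$
|\nu[D+S]-a|\leq C(\delta^{1/3}+1/U),
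$$
and \eqref{Abs} follows.
\end{proof}

\begin{proof}[Proof of Proposition \ref{Ratio}]
Fix $\Lambda$ and $\delta$ as in Lemmas \ref{LemS} and \ref{LemD}. For all large $U$, the three lemmas
show that $\sK$ is invariant. It contains $(g,\bar D,0)$. So every iterate
$f^{(n)}:=\cI^n(g+\bar D)$ is the sum of a triple in $\sK$, and $[f^{(n)}]_q\leq C$ by \eqref{Size}.
By Lemma \ref{Iter}, the iterates converge to a smooth solution $f$ on $[0,T]$ with datum $f_0$.

Let $t\geq T/A=t_m+1$ and $x\in\Omega_1$. Then $t\notin J$ and $\mu(x)=1$. We use \eqref{Cold},
\eqref{K1} and \eqref{Eta} for each iterate and pass to the limit. This gives
$$
\int_{B_r(\bar u)}f(t,x,v)\dif v\geq\tfrac18 .
$$
By H\"older's inequality,
\begin{equation}\label{Low}
\|f(t)\|_p\geq\tfrac18|B_r|^{1/p-1}|\Omega_1|^{1/p}\geq16A|\Omega_1|^{1/p}.
\end{equation}
On the other hand, $\|g(0)\|_p\leq|\Omega_2|^{1/p}\leq8|\Omega_1|^{1/p}$. Since $|\Omega_1|=8HL^2$,
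estimate \eqref{Beam} gives
$$
\|\bar D(0)\|_p\leq\|\bar D(0)\|_\infty^{1-1/p}\|\bar D(0)\|_1^{1/p}
\leq C\delta^{-1/p}\,U^{-(2+\gamma)(1-1/p)}\,|\Omega_1|^{1/p}.
$$
As $p>1$, this is at most $|\Omega_1|^{1/p}$ for large $U$. Hence
$\|f_0\|_p\leq9|\Omega_1|^{1/p}$, and \eqref{Low} proves the proposition.
\end{proof}

\begin{remark}\rm
The condition $\gamma<1$ makes the gas transparent to fast particles. For hard spheres the mean free
path does not grow with the speed, so the scattered particles would collide inside the slab. The
condition $\gamma\geq0$ gives $L\leq\delta U$, which keeps the beam from destroying itself.
\end{remark}

\subsection{Proof of Theorem \ref{Main}}

For $f,g\geq0$ and $p<\infty$ we have
\begin{equation}\label{Int}
f\geq g-(g-f)^+,\qquad\|(g-f)^+\|_p^p\leq\|g\|_\infty^{p-1}\|f-g\|_1 .
\end{equation}
In Lemma \ref{Super}, Proposition \ref{Stab} shows that $\|f_y-g_y\|_1\to0$ uniformly in $t$.
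By \eqref{Int}, as $|y|\to\infty$,
\begin{equation}\label{Add}
\|f_y(t)\|_p^p\geq\|f^1(t)\|_p^p+\|f^2(t)\|_p^p-o(1),\quad\text{uniformly in }t .
\end{equation}

Let $h$ be the solution on $[0,T_0]$ given by Proposition \ref{Ratio} with $A=8/\eps^2$. For $M,c>0$,
the function
\begin{equation}\label{Scale}
h_{M,c}(t,x,v):=Mh(\lambda t,\lambda x/c,v/c),\qquad\lambda:=Mc^{3+\gamma},
\end{equation}
is a smooth solution on $[0,T_0/\lambda]$. Let $p<\infty$. With a constant depending on $h$,
\begin{equation}\label{Norms}
\|h_{M,c}(0)\|_p^p=M^pc^6\lambda^{-3}\|h(0)\|_p^p,\qquad
\frac{\cN(h_{M,c}(0))}{\|h_{M,c}(0)\|_p^p}\preceq M^{1-p}\big(1+c^2+|\log M|\big).
\end{equation}
Suppose that both quantities in \eqref{Norms} are small enough. Let $f_0$ be a sum of translates in
$x$ of $h_{M,c}(0)$, with disjoint supports, and choose their number so that
$\eps/4\leq\|f_0\|_p\leq\eps/2$. Then $\cN(f_0)\leq\eps/2$. We add the translates one at a time, each
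far from the previous ones. Lemma \ref{Super} and \eqref{Add} give a smooth solution $f$ on
$[0,T_0/\lambda]$ with
$$
\|f(t)\|_p\geq\tfrac12A\|f_0\|_p\geq1/\eps\quad\text{for }T_0/(A\lambda)\leq t\leq T_0/\lambda .
$$
It remains to choose $M$ and $c$.

For (i), take $M=T_0c^{-3-\gamma}$, so that $\lambda=T_0$, and let $c\to0$. The first quantity in
\eqref{Norms} is a multiple of $c^{6-p(3+\gamma)}$. Thus both quantities tend to zero, and the velocity
support shrinks to the origin.

For (ii) with $p<\infty$, take $c=M^{(p-1)/3}$ and let $M\to\infty$. Then $\lambda\to\infty$. The first
quantity is a multiple of $M^{p-3}c^{-3-3\gamma}\leq M^{-2}$, and the second is $O(M^{(1-p)/3})$.

For (ii) with $p=\infty$, use a single copy with $M\|h(0)\|_\infty=\eps/2$, and let $c\to\infty$.
Then $\lambda\to\infty$ and $\cN(h_{M,c}(0))=O(c^{-1-3\gamma})$. \qed

\subsection{Proof of Theorem \ref{Loss}}

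(i) We construct smooth solutions $g^j$ on $[0,1]$ by induction, starting from $g^0=0$. Let $C_j$ be
the factor $3\exp(\cdots)$ in Proposition \ref{Stab} for $g=g^j$, and let
$$
\delta_j:=2^{-j}\Big(1+\sup_{t\leq1}\|g^j(t)\|_\infty\Big)^{1-p}.
$$
Given $g^0,\dots,g^{j-1}$, put $\eps_j:=2^{-j}\min_{i<j}\delta_i/C_i\leq2^{-j}$. Let $f^j$ be the
solution of Theorem \ref{Main}(i) for $\eps_j$. Let $g^j$ be the smooth solution whose datum is
$g^{j-1}(0)$ plus a translate of $f^j(0)$. By Lemma \ref{Super} and \eqref{Add}, we may take the
translation so large that the new piece of the datum is supported in $\{|x|>j\}$, away from the old
pieces, and that
\begin{equation}\label{Ind}
\inf_{2^{-j}\leq t\leq1}\|g^j(t)\|_p\geq2^{j-1},\qquad
\int_{\R^3}\jb v^\gamma\sup_{t\leq1,\,|x|\leq j}|g^j-g^{j-1}|\dif v\leq2^{-j}.
\end{equation}
The limit $f_0:=\lim g^j(0)$ is smooth, vanishes for $|v|\geq1$, and has $\cN(f_0)+\|f_0\|_p\leq1$.

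Let $f$ be either an admissible solution with datum $f_0$, or one of the $g^k$ with $k>j$.
By Proposition \ref{Stab},
\begin{equation}\label{Close}
\sup_{t\leq1}\|f(t)-g^j(t)\|_{1,2}\leq C_j\sum_{k>j}\eps_k\leq\delta_j .
\end{equation}
Hence $g^j$ converges in $\|\cdot\|_{1,2}$, uniformly in $t$, and every admissible solution equals the
limit $f$. By the second inequality in \eqref{Ind}, the gain and loss terms of $g^j$ converge in
$L^1_{\rm loc}$ to those of $f$. So $f$ is indeed admissible. Finally, \eqref{Int}, \eqref{Ind} and
\eqref{Close} give $\|f(t)\|_p\geq2^{j-1}-1$ for $2^{-j}\leq t\leq1$ and every $j$.

\medskip

(ii) Let $O\subset\R^3$ be a ball with rational center $x_0$ and rational radius, and let $k\geq1$ be
an integer. Consider the set of $f_0\in\cX_p$ such that every admissible solution on $[0,1/k]$ satisfies
$$
\sup_{t\leq1/k}\|f(t)\|_{L^p(O\times\R^3)}\geq k .
$$
By Baire's theorem, it suffices to show that the interior of this set is dense.

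Let $0\leq\bar f_0\in C_c^\infty(\R^6)$ and $\eps\in(0,1)$. By Lemma \ref{Iter}, the datum $\bar f_0$
has a smooth solution $\bar f$ for a short time. Let $h$ be the solution on $[0,T_0]$ given by
Proposition \ref{Ratio} with $A=2k/\eps$. For large $\lambda$, put
$$
n:=\big\lceil\eps^p\lambda^{3-p}\|h(0)\|_p^{-p}\big\rceil,\qquad P:=\lambda^{p/6}.
$$
Choose distinct points $y_1,\dots,y_n$ of the lattice $x_0+\lambda^{-1}P\Z^3$ within distance
$O(n^{1/3}P/\lambda)=O(\lambda^{-p/6})$ of $x_0$. On $[0,T_0/\lambda]$, define
$$
h_j(t,x,v):=\lambda h(\lambda t,\lambda(x-y_j),v),\qquad g:=\bar f+\sum_{j=1}^nh_j .
$$
By \eqref{Scale}, each $h_j$ is a solution.

Let $\lambda\to\infty$. The data $h_j(0)$ then have disjoint supports. Since $p<3$, their sum has
$L^p$-norm tending to $\eps$. Its weighted $L^1$-norm is $O(n\lambda^{-2})=O(\lambda^{1-p})$. So $g(0)$
is within $2\eps$ of $\bar f_0$ in $\cX_p$ for large $\lambda$. Moreover,
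\begin{equation}\label{Big}
\|g(T_0/\lambda)\|_{L^p(O\times\R^3)}^p\geq\sum_{j=1}^n\|h_j(T_0/\lambda)\|_{L^p(O\times\R^3)}^p
\geq(2k)^p-o(1).
\end{equation}
The rapid decay of $h$ and $\bar f$ gives $g\preceq\lambda\jb v^{-7}$, with a constant independent of
$\lambda$. So the exponential factor in Proposition \ref{Stab} stays bounded. The error is
$$
e=-2\sum_{i<j}Q(h_i,h_j)-2\sum_jQ(\bar f,h_j).
$$
Again by rapid decay,
$$
\int_0^{T_0/\lambda}\|e\|_{1,2}\dif t\preceq\sum_{i<j}\lambda^{-2}|\lambda(y_i-y_j)|^{-4}+n\lambda^{-3}
\preceq n\lambda^{-2}\big(P^{-4}+\lambda^{-1}\big)=o(\lambda^{1-p}).
$$
Let $f$ be any admissible solution on $[0,1/k]$ with $\|f_0-g(0)\|_{1,2}<\lambda^{-p}$. Proposition
\ref{Stab} and \eqref{Int} give
$$
\sup_{t\leq T_0/\lambda}\|(g-f)^+(t)\|_p^p\preceq\lambda^{p-1}o(\lambda^{1-p})=o(1),
$$
uniformly over such $f$. By \eqref{Big}, for large $\lambda$ we have
$\|f(T_0/\lambda)\|_{L^p(O\times\R^3)}\geq k$. Thus $g(0)$ is an interior point of the set above.
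Since nonnegative test functions are dense in $\cX_p$, the theorem is proved. \qed

\section{Appendix}

\subsection{Carleman's representation and proof of Lemma \ref{Gauss}}\label{A1}

For fixed $v$ and $v_*$, the point $v'$ runs over the sphere $\{(v'-v)\cdot(v'-v_*)=0\}$, which has
radius $|v-v_*|/2$. Hence
$$
\dif\sigma=4|v-v_*|^{-1}\delta_0\big((v'-v)\cdot(v'-v_*)\big)\dif v' .
$$
Let $\mathcal P$ be the plane through $v'$ orthogonal to $v'-v$. Integrating first in $v_*$, we obtain
Carleman's formula: for $\Psi\geq0$,
$$
\int_{\R^3}\!\int_{\Sp^2}\Psi(v_*,v')\dif\sigma\dif v_*
=4\int_{\R^3}\frac1{|v'-v|}\int_{\mathcal P}\frac{\Psi(v_*,v')}{|v-v_*|}\dif v_*\dif v' .
$$
We have $E_\beta(v')E_\beta(v_*')=E_\beta(v)E_\beta(v_*)$, and $|v-v_*|\geq|v'-v_*|$ on $\mathcal P$.
Therefore
$$
Q^+(\varphi E_\beta,E_\beta)(v)\preceq E_\beta(v)\int_{\R^3}\frac{\varphi(v')}{|v'-v|}
\int_{\mathcal P}|v'-v_*|^{\gamma-1}E_\alpha(v_*)\dif v_*\dif v' .
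$$
The integral over $\mathcal P$ is bounded because $-1\leq\gamma-1<0$. This proves the first estimate.
The second follows from $Q^+(E_\beta,E_\beta)=\nu[E_\beta]E_\beta$. For \eqref{Small}, take
$\varphi=1_ZE_\alpha$. \qed

\subsection{Proof of Lemma \ref{Hom}}\label{A2}

It suffices to prove the bound for the kernels $B1_{\{|v|^2+|v_*|^2\leq k\}}$, with constants
independent of $k$. For these kernels $G$ does not change on $\{|v|^2>k\}$, and the equation is an
ordinary differential equation in $L^\infty(B_{\sqrt k})$. The computations below are thus justified,
and they show that the solution stays bounded on $[0,T]$.

We first bound a Gaussian moment. Let $a_0\leq\min\{1,\alpha_0/2\}$ be small, and put
$$
a(t):=a_0\Big(1-\frac t{2T}\Big),\qquad\psi:=\e^{a(t)|v|^2}-1,\qquad z(t):=\int_{\R^3}G\psi\dif v .
$$
Then $z(0)\preceq a_0$. Since $s\mapsto\e^{as}-1$ is superadditive,
$$
\psi(v')+\psi(v_*')\leq\psi(v)+\psi(v_*)+\psi(v)\psi(v_*).
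$$
Also $1-\e^{-s}\leq s^{1-\gamma/2}$, which gives $|v|^\gamma\psi\leq a_0^{1/2}|v|^2\e^{a|v|^2}$.
Using $|v-v_*|^\gamma\leq|v|^\gamma+|v_*|^\gamma$, we find
$$
z'\leq\Big(a_0^{1/2}z-\frac{a_0}{2T}\Big)\int_{\R^3}|v|^2\e^{a|v|^2}G\dif v .
$$
If $a_0$ is small in terms of $K_0,\alpha_0,T$, the bracket is negative at $t=0$. Then $z$ is
nonincreasing on $[0,T]$. With $\alpha:=a_0/2$, the function $\varphi:=G/E_\alpha$ therefore satisfies
$\int\varphi\dif v\preceq1$ on $[0,T]$.

We pass to a pointwise bound by Carleman's method \cite{Ca}. Let
$$
I(t):=\sup_{y\in\R^3}\int_{\R^3}\frac{\varphi(t,v)}{|v-y|}\dif v .
$$
We have $\partial_t\varphi\leq Q^+(\varphi,\varphi)$. By Newton's theorem,
$\int_{\Sp^2}|v'-y|^{-1}\dif\sigma\leq8\pi/|v-v_*|$. So \eqref{Weak} gives
$$
I(t)\preceq1+\int_0^t\!\int_{\R^6}|v-v_*|^{\gamma-1}\varphi(v)\varphi(v_*)\dif v\dif v_*\dif s
\preceq1+\int_0^tI(s)\dif s .
$$
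Hence $I\preceq1$ on $[0,T]$. By Lemma \ref{Gauss},
$$
\partial_t\varphi\leq Q^+(G,G)/E_\alpha\preceq I(t)\|\varphi(t)\|_{L^\infty}.
$$
Gronwall's inequality now bounds $\|\varphi(t)\|_{L^\infty}$ on $[0,T]$. \qed

\begin{thebibliography}{99}

\bibitem{Ar1} L. Arkeryd, On the Boltzmann equation I, II.
\emph{Arch. Rational Mech. Anal.} \textbf{45} (1972), 1--34.

\bibitem{Ar2} L. Arkeryd, $L^\infty$ estimates for the space-homogeneous Boltzmann equation.
\emph{J. Statist. Phys.} \textbf{31} (1983), 347--361.

\bibitem{BCG} J. Bedrossian, J. Chen, M. P. Gualdani, S. Ji, V. Vicol and J. Yang, Finite time
singularities in the Landau equation with very hard potentials. arXiv:2602.05981.

\bibitem{Bo} F. Bouchut, Hypoelliptic regularity in kinetic equations.
\emph{J. Math. Pures Appl.} \textbf{81} (2002), 1135--1159.

\bibitem{Ca} T. Carleman, \emph{Probl\`emes math\'ematiques dans la th\'eorie cin\'etique des gaz}.
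Almqvist \& Wiksell, Uppsala, 1957.

\bibitem{CGSZ} X. Chen, Y. Guo, S. Shen and Z. Zhang, Sharp $H^s_x$ ill-posedness of the hard-sphere
Boltzmann equation. arXiv:2606.01331.

\bibitem{CH} X. Chen and J. Holmer, Well/ill-posedness bifurcation for the Boltzmann equation with
constant collision kernel. arXiv:2206.11931.

\bibitem{CSZ} X. Chen, S. Shen and Z. Zhang, Well/ill-posedness of the Boltzmann equation with soft
potential. arXiv:2310.05042.

\bibitem{CZ} Z.-Q. Chen and X. Zhang, $L^p$-maximal hypoelliptic regularity of nonlocal kinetic
Fokker--Planck operators. \emph{J. Math. Pures Appl.} \textbf{116} (2018), 52--87.

\bibitem{Da} R. O. Davies, On accessibility of plane sets and differentiation of functions of two real
variables. \emph{Proc. Cambridge Philos. Soc.} \textbf{48} (1952), 215--232.

\bibitem{DM} L. Desvillettes and C. Mouhot, About $L^p$ estimates for the spatially homogeneous
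Boltzmann equation. \emph{Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire} \textbf{22} (2005), 127--142.

\bibitem{DL} R. J. DiPerna and P.-L. Lions, On the Cauchy problem for Boltzmann equations: global
existence and weak stability. \emph{Ann. of Math.} \textbf{130} (1989), 321--366.

\bibitem{DHWY} R. Duan, F. Huang, Y. Wang and T. Yang, Global well-posedness of the Boltzmann equation
with large amplitude initial data. arXiv:1603.06037.

\bibitem{Fa} K. J. Falconer, Sets with prescribed projections and Nikodym sets.
\emph{Proc. London Math. Soc.} \textbf{53} (1986), 48--64.

\bibitem{GPV} I. M. Gamba, V. Panferov and C. Villani, Upper Maxwellian bounds for the spatially
homogeneous Boltzmann equation. \emph{Arch. Ration. Mech. Anal.} \textbf{194} (2009), 253--282.

\bibitem{GHS} W. Golding, C. Henderson and L. Silvestre, Pointwise bounds and obstructions to blowup
for the Landau and Boltzmann equations. arXiv:2605.20426.

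\bibitem{Gu} T. Gustafsson, Global $L^p$-properties for the spatially homogeneous Boltzmann equation.
\emph{Arch. Rational Mech. Anal.} \textbf{103} (1988), 1--38.

\bibitem{HJKLP} L. He, J.-C. Jiang, J.-I. Kim, D. Lee and S. Park, A kinetic concentration criterion
for large-data Boltzmann dynamics. arXiv:2610.12093.

\bibitem{HJKL} L.-B. He, J.-C. Jiang, H.-W. Kuo and M.-H. Liang, The $L^p$ estimate for the gain term
of the Boltzmann collision operator and its application. arXiv:2404.05517.

\bibitem{He} H. F. Hess, Evaporative cooling of magnetically trapped and compressed spin-polarized
hydrogen. \emph{Phys. Rev. B} \textbf{34} (1986), 3476--3479.

\bibitem{IS} C. Imbert and L. Silvestre, Global regularity estimates for the Boltzmann equation without
cut-off. \emph{J. Amer. Math. Soc.} \textbf{35} (2022), 625--703.

\bibitem{JSWZZ} N. Jiang, F. Shao, D. Wei, Z. Zhang and K. Zhou, On blow-up for the cut-off Boltzmann
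equation with very hard potentials. arXiv:2611.02970.

\bibitem{Li} P.-L. Lions, Compactness in Boltzmann's equation via Fourier integral operators and
applications I, II. \emph{J. Math. Kyoto Univ.} \textbf{34} (1994), 391--427, 429--461.

\bibitem{Ma} N. B. Maslova, \emph{Nonlinear Evolution Equations: Kinetic Approach}.
World Scientific, 1993.

\bibitem{MV} C. Mouhot and C. Villani, Regularity theory for the spatially homogeneous Boltzmann
equation with cut-off. \emph{Arch. Ration. Mech. Anal.} \textbf{173} (2004), 169--212.

\bibitem{OAI} OpenAI, Nonuniqueness with local conservation for the hard-sphere Boltzmann equation.
Preprint, 2026, \texttt{github.com/openai/math}.

\bibitem{Vi} C. Villani, A review of mathematical topics in collisional kinetic theory. In
\emph{Handbook of Mathematical Fluid Dynamics}, Vol. I, North-Holland, 2002, 71--305.

\end{thebibliography}

\end{document}
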